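# Contractible Liouville domains that are not Weinstein

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every even dimension $2n\ge4$ we construct a contractible Liouville domain, built from handles of index at most $n$, that has no symplectic embedding into any Weinstein manifold of the same dimension. For $n\ge3$ it is diffeomorphic to the ball. Thus a Liouville domain of half-dimensional topological type need not be Liouville homotopic to a Weinstein domain. The basic example is a thickening of the figure-eight knot exterior. It also answers a question of Hozoori about bi-contact plugs.

## 1. Introduction

A *Liouville domain* $(W^{2n},\lambda)$ is a compact manifold with $\omega=d\lambda$ symplectic, such that the Liouville field $Z$, defined by $\iota_Z\omega=\lambda$, points outward along $\partial W$. It is *Weinstein* if $Z$ is gradient-like for a Morse function. A Weinstein domain has a handle decomposition with indices at most $n$. It is a well-known problem whether this topological condition is the only obstruction.

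> **Question** (see [BC, Question 1.2]). Is every Liouville domain with the homotopy type of a half-dimensional CW complex Liouville homotopic to a Weinstein domain?

### Previous results

- Non-Weinstein Liouville domains were constructed by McDuff [Mc], Geiges [Ge], Mitsumatsu [Mi], Massot–Niederkrüger–Wendl [MNW] and Huang [Hu]. Such domains also lead to Liouville fillable contact manifolds without Weinstein fillings [Bo, BGMZ]. To my knowledge, every domain previously known to be non-Weinstein violates the topological condition.
- Eliashberg–Ogawa–Yoshiyasu [EOY] proved that a stabilized Liouville manifold $V\times\mathbb C$ satisfying the topological condition is symplectomorphic to a Weinstein manifold. Breen–Christian [BC] proved that torus bundle domains are stably Weinstein.
- Cieliebak–Lazarev–Massoni–Moreno [CLMM] found non-Weinstein behaviour in the wrapped Fukaya categories of Anosov Liouville domains. These domains have disconnected boundary.
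- Hozoori [Ho] constructed four-dimensional Liouville domains from repelling partially hyperbolic bi-contact plugs. He proposed them as candidates for the Question, and asked whether all of them are Liouville homotopic to Weinstein domains.

### New results

We answer the Question negatively in every dimension at least four.

**Theorem A.** *For every $n\ge2$ there is a Liouville domain $V_n$ of dimension $2n$ with the following properties.*

1. *$V_n$ is contractible and has a handle decomposition with indices at most $n$. For $n\ge3$ it is diffeomorphic to the closed ball.*
2. *$V_n$ has no symplectic embedding into any Weinstein manifold of dimension $2n$.*
3. *$V_n$ contains a closed exact Lagrangian torus.*

Liouville homotopic domains have exact symplectomorphic completions [CE, Proposition 11.8]. So $V_n$ is not Liouville homotopic to a Weinstein domain.

**Corollary B.** *Every Liouville domain of dimension at least six carries another Liouville structure, in the same homotopy class of nondegenerate 2-forms, that embeds symplectically in no Weinstein manifold of the same dimension.*

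Both statements come from one explicit example. An embedding $e$ is *exact* if $e^*\lambda-\lambda$ is exact. Corners are rounded without comment.

**Theorem C.** *Let $M$ be the exterior of the figure-eight knot. There is a Liouville domain $W\cong M\times[-1,1]$ such that, for every closed connected manifold $Q$ (possibly a point) and every disc bundle $D^*Q$, the product $W\times D^*Q$ has no exact embedding into a Weinstein manifold of the same dimension.*

**Theorem D.** *The manifold $M$ carries a cooriented repelling partially hyperbolic bi-contact plug whose Liouville domain, in the sense of [Ho], is Liouville homotopic to $W$. In particular, that domain is not Liouville homotopic to a Weinstein domain.*

We make no claim about other fillings of the contact boundaries.

### Method

The domain $W$ contains an exact Lagrangian torus $T$ and a non-exact Lagrangian punctured torus that spirals onto $T$. The Liouville flow returns the punctured torus to itself with one turn of the spiral unwound. A quantitative Eilenberg swindle then shows that $T$, with a suitable local system, has zero Floer homology with every conical exact Lagrangian in every Liouville manifold containing $W$. In a Weinstein manifold this contradicts generation by cocores.

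The construction combines Smale's derived-from-Anosov map [Sm], as used by Franks–Williams [FW], with the linear Liouville forms of [Mi]. The idea of placing a repelling invariant torus next to an attractor comes from [Ho]. Beyond the standard analysis of Floer strips, the only Floer-theoretic input is the generation theorem of [CDGG, GPS].

## 2. The obstruction

Put $\mathbb F=\mathbb Z/2$, $R=\mathbb F[z^{\pm1}]$ and $\mathbb K=\mathbb F(z)$. All complexes are ungraded. A *Liouville manifold* $X$ is the completion of a Liouville domain, and $\phi^t$ denotes the Liouville flow. A *conical Lagrangian* is a properly embedded exact Lagrangian $L\subset X$ with $\lambda|_L=0$ outside a compact set.

Let $T\subset X$ be a closed exact Lagrangian, and let $\widetilde T\to T$ be an infinite cyclic covering with deck generator $z$. For conical $L$ transverse to $T$, let $CF(T,L;R)$ be the $\mathbb F$-vector space generated by the points of $\widetilde T$ over $T\cap L$. Its differential counts rigid holomorphic strips together with a lift to $\widetilde T$ of their boundary on $T$. This is a finitely generated free $R$-complex. We write
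$$HF(T,L;\mathbb K)=H\big(CF(T,L;R)\otimes_R\mathbb K\big).$$
This is Floer homology with a rank one $\mathbb K$-local system $\mathcal L$ on $T$. It is invariant under compactly supported Hamiltonian isotopies of $L$.

We use the following theorem.

**Generation theorem** ([CDGG, Theorem 1.1], also [GPS]). *The wrapped Fukaya category of a finite type Weinstein manifold of dimension $2n$ is generated by the Lagrangian cocores of its critical points of index $n$.*

**Proposition 2.1.** *If $X$ is a finite type Weinstein manifold, then $HF(T,C;\mathbb K)\ne0$ for some cocore $C$.*

*Proof.* Apply the generation theorem to $(X\times X,\lambda\oplus-\lambda)$, whose cocores are the products $C_i\times C_j$ of cocores of $X$. The diagonal $\Delta$ is conical, so it is isomorphic to a twisted complex of these products.

Give $T\times T$ the local system $\mathcal L\boxtimes\mathcal L^{-1}$. Since $T\times T$ is compact, $CF(T\times T,-)$ is a module over the wrapped category whose cohomology is ordinary Floer homology. If all $HF(T,C_i;\mathbb K)$ vanish, the Künneth formula shows that this module is acyclic on every $C_i\times C_j$, and hence on $\Delta$. But its cohomology on $\Delta$ is
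$$HF((T,\mathcal L),(T,\mathcal L))=H^*(T;\mathbb K)\ne0.\qquad\square$$

**Definition 2.2.** Let $(W,\lambda)$ be a Liouville domain, and let $T\subset\operatorname{int}W$ be a closed connected Lagrangian along which $Z$ vanishes. Fix an infinite cyclic covering $\widetilde T\to T$ with deck generator $z$, and a smooth function $\tau:\widetilde T\to\mathbb R$ with $\tau\circ z=\tau+1$ and with $0$ as a regular value.

A *spiral onto $T$* consists of a manifold $P$ without boundary, a diffeomorphism $z:P\to P$, a number $\mu>1$, and a smooth family of Lagrangian immersions $i_r:P\to\operatorname{int}W$, $r\in[0,1]$, satisfying the following conditions.

- **(S1)** $P$ is the union of a compact manifold and $P_\infty=\{\tau\ge0\}\subset\widetilde T$ along their boundaries. On $P_\infty$ the two maps $z$ agree, and each $i_r$ is the covering projection to $T$.
- **(S2)** $i_r^*\lambda=i_0^*\lambda+dg_r$ for a smooth family of functions $g_r$ vanishing on $P_\infty$, with $g_0=0$.
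- **(S3)** $i_1\circ z=\phi^{-a}\circ i_0$, where $a=\log\mu$.
- **(S4)** Each $i_r$ lifts to a proper $\pi_1$-injective embedding $\tilde\imath_r$ into a covering space $\widetilde W$ of $W$.

The Lagrangian $T$ is exact, because $\lambda$ vanishes wherever $Z$ does. The immersions $i_r$ need not be exact.

**Theorem 2.3.** *Suppose $W$ contains a spiral onto $T$. Let $X$ be a Liouville manifold containing $W$ as a codimension zero submanifold, with $\lambda_X|_W=\lambda$. Then $HF(T,L;\mathbb K)=0$ for every conical Lagrangian $L\subset X$.*

This is proved in Sections 4 and 5.

**Corollary 2.4.** *A Liouville domain containing a spiral has no exact embedding into a Weinstein manifold of the same dimension.*

*Proof.* The image would lie in a Weinstein subdomain, so we may assume that the target $X$ has finite type. Subtract the differential of a compactly supported function from $\lambda_X$ to arrange $\lambda_X|_W=\lambda$. The original cocores remain conical, and their Floer homology with $T$ is unchanged. Now Theorem 2.3 contradicts Proposition 2.1. $\square$

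## 3. The example

### 3.1. The manifold

Let $f_0$ be the automorphism $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of $\mathbb T^2$. Put
$$\mu=\tfrac{3+\sqrt5}{2},\qquad a=\log\mu\in(0.9,1),\qquad \nu=\tfrac65 .$$
In linear eigencoordinates, $f_0(x,y)=(x/\mu,\mu y)$. The forms $dx,dy$ are globally defined.

Choose a function $\kappa_0$ with $0<\kappa_0'\le\nu$, equal to $\nu x$ near $0$ and to $x/\mu$ outside a small interval. Choose a bump function $0\le\chi_0\le1$ with small support, equal to $1$ near $0$. Modify $f_0$ in a small box about the origin by setting
$$f(x,y)=\big(\chi_0(y)\kappa_0(x)+(1-\chi_0(y))x/\mu,\ \mu y\big).$$
Then $f$ is a diffeomorphism, isotopic to $f_0$ relative to $0$, and
$$f^*dy=\mu\,dy,\qquad f_*\partial_x=k\,\partial_x\quad\text{for a function }0<k\le\nu .$$
On a small round disc $B$ about $0$ we have $f(x,y)=(\nu x,\mu y)$.

Let $U=\bigcup_{j\ge0}f^j(B)\setminus\{0\}$. Define $h$ on $B\setminus\{0\}$ by $h(\nu^tx,\mu^ty)=t$ for $(x,y)\in\partial B$ and $t\le0$. Extend it to $U$ by the rule $h\circ f=h+1$. The quotient $U/f$ is a torus.

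On $\mathbb T^2\times\mathbb R$ put
$$F(p,\theta)=(f(p),\theta+1),\qquad v(p,\theta)=h(p)-\theta,$$
with $v=-\infty$ for $p=0$ and $v=+\infty$ for $p\notin U\cup\{0\}$. The function $v$ is $F$-invariant. Its finite sublevel sets descend to tubular neighbourhoods of the circle $\{p=0\}$ in the mapping torus. For a small $v_0>0$, set
$$\widetilde M=\{v\ge-v_0\},\qquad M=\widetilde M/F .$$
This is the once-punctured torus bundle with monodromy $f_0$, which is the figure-eight knot exterior.

### 3.2. The Liouville form

Choose a smooth nondecreasing function $\psi$ with $\psi(v)=v$ for $v\le\frac12$ and $\psi(v)=1$ for $2\le v\le+\infty$. On $\widetilde M$ define
$$c=e^{-a\theta}\psi(v),\qquad \alpha=c\,dy .$$
The form $\alpha$ is smooth and $F$-invariant. For $v_0<1$ we have
$$\partial_\theta c=-e^{-a\theta}(a\psi+\psi')<0. \tag{1}$$

Choose $\zeta:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$, with $0\le\zeta'\le2$. Let $\beta$ be the $F$-invariant form given for $0\le\theta\le1$ by
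$$\beta=(1-\zeta(\theta))\,dx+\zeta(\theta)\,f_*dx .$$
The function $b=\beta(\partial_x)$ is positive, and $\partial_\theta\log b$ is $F$-invariant. For $0\le\theta\le1$ we have $b=1-\zeta+\zeta/k$. Where $k\le1$ this is nondecreasing in $\theta$. Where $k>1$ we have $b\ge1/k$, so $\partial_\theta\log b\ge-\zeta'(k-1)$. Therefore
$$\partial_\theta\log b\ge-\tfrac25. \tag{2}$$

Define
$$W=M\times[-\epsilon,\epsilon]_s,\qquad \lambda=\alpha+s\beta,\qquad \widetilde W=\widetilde M\times[-\epsilon,\epsilon].$$

**Lemma 3.1.** *For small $v_0$, and then small $\epsilon$, the pair $(W,\lambda)$ is a Liouville domain. Its Liouville field vanishes along the Lagrangian torus $T=\{v=0,\ s=0\}$.*

*Proof.* Neither $\alpha$ nor $\beta$ has a $d\theta$ component. So we can define
$$\mathcal D:\widetilde W\to T^*\mathbb T^2,\qquad \mathcal D(p,\theta,s)=(p,\ c\,dy+s\beta).$$
This map pulls the canonical form back to $\lambda$, and it intertwines $F$ with the cotangent lift of $f$. By (1) and $b>0$, it is a local diffeomorphism along $s=0$. Since $M$ is compact, it is a local diffeomorphism everywhere when $\epsilon$ is small.

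Hence $d\lambda$ is symplectic and $Z$ corresponds to the fibrewise radial field. In particular $Z=Z^\theta\partial_\theta+Z^s\partial_s$. Along $s=0$,
$$Z^\theta=\frac{c}{\partial_\theta c}=-\frac{\psi}{a\psi+\psi'} .$$
The $dx$ coefficient of $\mathcal D$ is $sb$, so $Z(sb)=sb$. This gives
$$Z^s=s\,\big(1-Z^\theta\,\partial_\theta\log b\big).$$

Where $s=0$ and $v\ge0$, we have $0\le-Z^\theta\le1/a$, so the bracket is positive by (2). It remains positive on all of $W$ when $v_0$ and $\epsilon$ are small. Thus $Z$ points outward along $s=\pm\epsilon$.

At $v=-v_0$ and $s=0$ we have $Zv=-Z^\theta<0$. So $Z$ also points outward along $\partial M\times[-\epsilon,\epsilon]$ for small $\epsilon$. Finally, $\lambda$ vanishes at every point of $T$. $\square$

### 3.3. The spiral

The preimage of $T$ in $\widetilde W$ is $\widetilde T=\{(p,h(p),0):p\in U\}$, which we identify with $U$. We take $z=f^{-1}$ as deck generator.

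**Lemma 3.2.** *$W$ contains a spiral onto $T$, with $P=\mathbb T^2\setminus\{0\}$ and $z=f^{-1}$.*

*Proof.* For $p\in P$, the function $\theta\mapsto c(p,\theta)$ maps $\{\theta:v>0\}$ diffeomorphically onto $(0,\infty)$. So $\{c=1,\ s=0\}$ is the image of a smooth section $j$ of the projection $\widetilde W\to P$, and $\mathcal D\circ j$ is the graph of $dy$. On this section, over $U$, we have $0<\psi(v)=e^{a\theta}<\mu^{h(p)}$. Hence $v(j(p))\to0$ as $p\to0$.

Give $U$ an $f$-invariant metric. The map $\mathcal D$ descends to a local diffeomorphism from a neighbourhood of $T$ to $T^*(U/f)$, taking $T$ bijectively to the zero section. Therefore $\mathcal D$ maps an $F$-invariant neighbourhood $\mathcal N\subset\operatorname{int}\widetilde W$ of $\widetilde T$ diffeomorphically onto a disc bundle of constant radius in $T^*U$.

Choose $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. For large $N$ and $r\in[0,1]$, define closed forms on $P$ by
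$$\eta_r=d\big(\chi(h+N+r)\,y\big)\ \text{ on }B\setminus\{0\},\qquad \eta_r=dy\ \text{ elsewhere}.$$
On $B\setminus\{0\}$, the tensors $\mu^{-h}y$, $\mu^{-h}dy$ and $dh$ are invariant under $f^{-1}$, hence bounded. So $|\eta_r|\le C\mu^h$ there, with $C$ independent of $N$ and $r$.

For large $N$ we may therefore define $\tilde\imath_r=(\mathcal D|_{\mathcal N})^{-1}\circ\eta_r$ on $\{h<-N+1\}$, and $\tilde\imath_r=j$ outside $\{h\le-N\}$. The definitions agree on the overlap, because $j$ takes values in $\mathcal N$ there. Let $i_r$ be the projection of $\tilde\imath_r$ to $W$. Then $i_r^*\lambda=\eta_r$, so $i_r$ is a Lagrangian immersion.

Condition (S1) holds with $\tau=-h-N-2$. Condition (S2) holds with
$$g_r=\big(\chi(h+N+r)-\chi(h+N)\big)\,y .$$
Condition (S4) holds because $\tilde\imath_r$ is a section of $\widetilde W\to P$.

For (S3), note that $f^*\eta_0=\mu\eta_1$. Consequently the maps $\tilde\imath_1\circ f^{-1}$ and $\phi^{-a}\circ F^{-1}\circ\tilde\imath_0$ have the same composition with the local diffeomorphism $\mathcal D$. They agree on $P_\infty$, and $P$ is connected, so they agree everywhere. $\square$

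The product of a spiral with the zero section of $D^*Q$ is a spiral in $W\times D^*Q$. Thus **Theorem C follows from Corollary 2.4**, once Theorem 2.3 is proved.

## 4. An algebraic swindle

Let $\Lambda$ be the Novikov field of sums $\sum q^{t_i}$ over $\mathbb F$, with real exponents that are finite in number or tend to $+\infty$. It has the non-archimedean absolute value $|\sum q^{t_i}|=e^{-\min t_i}$. The norm of a vector or matrix is the supremum of the absolute values of its entries.

Fix $\mu>1$, and let $\sigma$ be the automorphism $q^t\mapsto q^{t/\mu}$ of $\Lambda$. It satisfies $|\sigma(x)|=|x|^{1/\mu}$.

### 4.1. Approximate rank

For a finite matrix $A$ over $\Lambda$ and $\varepsilon>0$, put
$$\rho_\varepsilon(A)=\min\{\operatorname{rank}A':\|A-A'\|\le\varepsilon\}.$$
This is nonincreasing in $\varepsilon$.

Gaussian elimination with pivots of maximal absolute value diagonalizes $A$ by isometries of the source and target. Suppose exactly $k$ diagonal entries have absolute value greater than $\varepsilon$. Deleting the others shows $\rho_\varepsilon(A)\le k$. There is also a $k$-dimensional subspace $E$ on which $|A\xi|>\varepsilon|\xi|$ for $\xi\ne0$. Every $A'$ within $\varepsilon$ of $A$ is injective on $E$, so $\rho_\varepsilon(A)=k$. For a Floer differential, $\rho_\varepsilon$ counts short bars in the sense of [UZ].

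We use four properties.

- **(R1)** $\rho_\varepsilon(A+B)\le\rho_\varepsilon(A)+\rho_\varepsilon(B)$. If $\|B_1\|\,\|B_2\|\le K$, then $\rho_{K\varepsilon}(B_1AB_2)\le\rho_\varepsilon(A)$.
- **(R2)** $\rho_\varepsilon(1_n\oplus A)=n+\rho_\varepsilon(A)$ for $\varepsilon<1$.
- **(R3)** $\rho_\varepsilon(\sigma A)=\rho_{\varepsilon^\mu}(A)$.
- **(R4)** If $A$ is $n\times n$ and $\|A^2\|\le\varepsilon^2$, then $\rho_\varepsilon(A)\le n/2$.

The first three are immediate from the two descriptions. For (R4), suppose $\dim E>n/2$. Then $E\cap AE\ne0$, so some nonzero $\xi\in E$ has $A\xi\in E$. This gives $|A^2\xi|>\varepsilon^2|\xi|$, a contradiction.

### 4.2. Asymptotically Toeplitz matrices

Fix a finite set $S$. We consider index sets $G$ consisting of the symbols $z^jx$, for $x\in S$ and $j\ge0$, together with finitely many further elements.

A matrix between two such sets is *null* if, for every $\varepsilon>0$, only finitely many entries have absolute value greater than $\varepsilon$. For an $S\times S$ matrix $\hat A=\sum_l A^{(l)}z^l$ over $R$, let $\operatorname{Toep}(\hat A)$ have entry $A^{(i-j)}_{yx}$ in position $(z^iy,z^jx)$, and zero entries elsewhere. Call $A$ *asymptotically Toeplitz with symbol $\hat A$* if $A-\operatorname{Toep}(\hat A)$ is null.

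Such matrices are bounded, and the entries of each row and column tend to zero. Their products are therefore defined and associative, and null matrices form an ideal. The difference $\operatorname{Toep}(\hat A)\operatorname{Toep}(\hat B)-\operatorname{Toep}(\hat A\hat B)$ has finitely many nonzero entries. Hence products are asymptotically Toeplitz, and symbols multiply. We use the same terms for block matrices.

Put $G_m=G\setminus\{z^jx:x\in S,\ j\ge m\}$, and let $A_m$ be the corresponding finite submatrix of $A$. Then
$$\hat A\text{ has entries in }\mathbb F[z]\quad\Longrightarrow\quad\|(AB)_m-A_mB_m\|\to0. \tag{3}$$
Indeed, the difference involves only entries of $A$ whose row is inside the truncation and whose column is outside it. The Toeplitz part vanishes there, and the null part tends to zero uniformly.

**Proposition 4.1.** *Let $d$ and $d'$ be asymptotically Toeplitz differentials on index sets $G$ and $G'$, with the same symbol $\hat d$, whose entries lie in $\mathbb F[z]$. Assume the following.*

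1. *For every $m\ge1$ there is a bijection $G'_m\cong G_{m-1}$ under which $d'_m=\sigma(d_{m-1})$.*
2. *There are asymptotically Toeplitz chain maps $\Phi:d\to d'$ and $\Psi:d'\to d$ that are inverse up to asymptotically Toeplitz homotopies.*
3. *The symbol $\hat\Phi$ is chain homotopic over $R$ to the identity of $(R^S,\hat d)$.*

*Then $(\mathbb K^S,\hat d)$ is acyclic.*

*Proof.* **Step 1: a homotopy with constant symbol.** Write $\hat\Phi=1+\hat d\hat B+\hat B\hat d$, and let $B=\operatorname{Toep}(\hat B)$. Replacing $\Phi$ by $\Phi+d'B+Bd$, we may assume $\hat\Phi=1$.

Let $H,H'$ be homotopies from $\Psi\Phi$ and $\Phi\Psi$ to the identities, and put
$$D=\begin{pmatrix}d&0\\ \Phi&d'\end{pmatrix},\qquad \Gamma_0=\begin{pmatrix}H&\Psi\\0&H'\end{pmatrix}.$$
Then $D^2=0$. The matrix $\Upsilon=D\Gamma_0+\Gamma_0D$ has the form $\left(\begin{smallmatrix}1&0\\ *&1\end{smallmatrix}\right)$. It commutes with $D$ and satisfies $\Upsilon^2=1$. So $\Gamma=\Gamma_0\Upsilon$ satisfies $D\Gamma+\Gamma D=1$.

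Consider the block rows $\pi=(1\ \ 0)$, $\pi'=(0\ \ 1)$ and $\Xi_0=(0\ \ \operatorname{Toep}(1))$. Since $\hat\Phi=1$, the matrix $e=\pi+d\,\Xi_0+\Xi_0D$ is null. Also $de=eD$. Therefore $\Xi=\Xi_0+e\Gamma$ has symbol $(0\ \ 1)$ and satisfies
$$d\,\Xi+\Xi D=\pi. \tag{4}$$

**Step 2: truncation.** The symbols of $d$, $D$ and $\Xi$ are polynomial in $z$. By (3) and (4), we have $\|D_m^2\|\to0$ and
$$\begin{pmatrix}1&0\\0&d'_m\end{pmatrix}
=\begin{pmatrix}1&0\\ \Phi_m&1\end{pmatrix}
\left[\begin{pmatrix}\Xi_m\\ \pi'_m\end{pmatrix}D_m+\begin{pmatrix}1\\0\end{pmatrix}d_m\Xi_m\right]+o(1).$$

Let $K=\max(1,\|\Phi\|,\|\Xi\|)^2$. Since $\mu>1$, we can fix $\varepsilon>0$ with $K\varepsilon<1$ and $(K\varepsilon)^\mu\le\varepsilon$. For large $m$, properties (R1), (R2) and (R4) give
$$|G_m|+\rho_{K\varepsilon}(d'_m)\ \le\ \rho_\varepsilon(D_m)+\rho_\varepsilon(d_m)\ \le\ \tfrac12\big(|G_m|+|G'_m|\big)+\rho_\varepsilon(d_m).$$
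Assumption 1 gives $|G'_m|=|G_m|-|S|$. Together with (R3), it also gives
$$\rho_{K\varepsilon}(d'_m)=\rho_{(K\varepsilon)^\mu}(d_{m-1})\ge\rho_\varepsilon(d_{m-1}).$$
Hence, for all large $m$,
$$\rho_\varepsilon(d_m)\ge\rho_\varepsilon(d_{m-1})+\tfrac12|S|. \tag{5}$$

**Step 3: growth of rank.** The matrix $\operatorname{Toep}(\hat d)_m$ describes the action of $\hat d$ on $(\mathbb F[z]/z^m)^S$. By Smith normal form over $\mathbb F[z]$, its rank is at most $m\operatorname{rank}_{\mathbb K}\hat d$. Since $d-\operatorname{Toep}(\hat d)$ is null,
$$\rho_\varepsilon(d_m)\le m\operatorname{rank}_{\mathbb K}\hat d+O(1).$$
Comparison with (5) gives $\operatorname{rank}_{\mathbb K}\hat d\ge|S|/2$. As $\hat d^2=0$, the complex is acyclic. $\square$

## 5. Floer theory of a spiral

We prove Theorem 2.3 by verifying the hypotheses of Proposition 4.1.

### 5.1. Setup

Perturb $L$ by a compactly supported Hamiltonian isotopy so that it is transverse to $i_0$, and hence to $T$. Put
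$$L_r=\phi^{-ar}(L),\qquad S=T\cap L,\qquad G=i_0^{-1}(L),\qquad G'=i_1^{-1}(L_1).$$
The $L_r$ form an exact isotopy, constant as subsets outside a compact set. The Liouville flow fixes $T$ pointwise, so $T\cap L_r=S$ for all $r$. By (S3), $G'=zG$.

All almost complex structures below are $\omega$-compatible and agree with a fixed cylindrical one outside a large compact set. Here *cylindrical* means of contact type and invariant under the Liouville flow.

Choose $J=(J_t)_{t\in[0,1]}$ with $J_0$ also cylindrical near the collar $\bigcup_{0\le t\le a}\phi^t(\partial W)$. Put $J'=\phi^{-a}_*J$. Then $J'_0=J_0$ near $\partial W$.

We consider finite energy pairs of smooth maps $u:\mathbb R\times[0,1]\to X$ and $\gamma:\mathbb R\to P$ satisfying
$$\partial_su+J_{s,t}\,\partial_tu=Y(s,t,u),\qquad u(s,0)=i_{r(s)}(\gamma(s)),\qquad u(s,1)\in L_{r(s)}. \tag{6}$$
Here $r:\mathbb R\to[0,1]$, the perturbation $Y$ has compact support, and $J_{s,0}=J_0$ near $\partial W$. At each end of the strip, the datum $(r,J,Y)$ equals one of the two *stationary* data $(0,J,0)$ and $(1,J',0)$, and $\gamma$ converges to a point of $G$ or $G'$ accordingly.

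We need the usual finite list of problems:

- the two stationary problems;
- one continuation problem in each direction;
- two one-parameter families, joining the stationary data to the concatenations of the continuation data.

Throughout this list, the data are stationary outside two $s$-intervals of bounded length, and are uniformly bounded with all derivatives.

The path $\gamma$ selects a local branch of the immersion. So Fredholm theory, exponential decay, generic regularity and gluing are the same as for embedded Lagrangians. See [Fl, FHS], [Se, §§8–9] for moving boundary conditions, and [Ak] for immersions. Choose $J_t$ for $0<t<1$, and the perturbations $Y$, so that all the problems are regular. Regularity for $J'$ follows from regularity for $J$ by (S3).

Compactness needs proof, because $P$ is neither compact nor exact.

Define the *weight* of a solution by
$$w(\gamma)=\int_\gamma i_0^*\lambda+g_{r(+\infty)}(\gamma(+\infty))-g_{r(-\infty)}(\gamma(-\infty)).$$
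It is homotopy invariant and additive under concatenation. For stationary data it equals $\int_\gamma i_r^*\lambda$.

The energy is
$$\mathcal E(u)=\tfrac12\int|du|^2=\int u^*\omega+\tfrac12\int|Y|^2 .$$
Apply Stokes' theorem. By (S2), the boundary $t=0$ contributes $w(\gamma)$, up to a bounded multiple of $\int|r'|\,ds$. The boundary $t=1$ contributes a bounded amount, since the $L_r$ have a smooth family of bounded primitives. Thus
$$|\mathcal E(u)-w(\gamma)|\le C \tag{7}$$
for one constant $C$ and all the problems.

### 5.2. Compactness

Give $P$ the metric pulled back by $i_0$. It is complete, and it is periodic on $P_\infty$.

**Lemma 5.1.** *For every $\mathcal E_0$, solutions with $\mathcal E(u)\le\mathcal E_0$ lie in a fixed compact subset of $X$, and $|du|$ and the diameter of $\gamma(\mathbb R)\subset P$ are uniformly bounded.*

*Proof.* The integrated maximum principle [AS, Lemma 7.2], applied in the cylindrical end, confines $u$ to a compact set.

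*Gradient bound.* Suppose the gradients are unbounded. The usual rescaling gives maps with locally bounded gradients, whose boundary lifts are uniformly Lipschitz on compact sets. Their boundary conditions are therefore locally embedded and belong to a compact family, so elliptic estimates apply. In the limit we obtain a nonconstant holomorphic plane or half-plane $\bar u$ of finite energy.

Removal of singularities and exactness exclude a plane, and a half-plane with boundary on $L_r$ or on $T$. The case of $T$ includes sequences whose boundary lifts escape to infinity in $P$. In the remaining case, $\bar u:\mathbb H\to X$ has boundary $i_r\circ\bar\gamma$ for a fixed $r$ and a path $\bar\gamma:\mathbb R\to P$. Its almost complex structure is cylindrical near $\partial W$.

By finite energy there are half-discs $B_k$ exhausting $\mathbb H$ whose semicircles $c_k$ satisfy $\operatorname{length}\bar u(c_k)\to0$. The set $i_r(P)$ is compact in $\operatorname{int}W$, so $\bar u(\partial B_k)\subset\operatorname{int}W$ for large $k$. The integrated maximum principle at $\partial W$ gives $\bar u(B_k)\subset W$. Hence $\bar u$ lifts to $\widetilde W$, with boundary $\tilde\imath_r\circ\bar\gamma$.

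Let $p_k,p_k'\in P$ be the values of $\bar\gamma$ at the ends of $c_k$. The distance between their images in $\widetilde W$ tends to zero. We claim that, after passing to a subsequence, they are joined by paths $b_k$ in $P$ whose lengths tend to zero.

If either sequence has a bounded subsequence, this follows because $\tilde\imath_r$ is a proper embedding. Otherwise both sequences go to infinity in $P_\infty$. Join their images in $T$ by a short path, and lift it to $P_\infty$ starting at $p_k$. Its endpoint and $p_k'$ have nearby images in $\widetilde W$ with the same projection to $W$. These images coincide, so the endpoint is $p_k'$ by injectivity. This proves the claim.

The loop in $P$ formed by $b_k$ and the segment of $\bar\gamma$ from $p_k$ to $p'_k$ is contractible in $\widetilde W$. By (S4) it is contractible in $P$, so the closed form $i_r^*\lambda$ has zero integral over it. Stokes' theorem now gives
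$$\int_{B_k}\bar u^*\omega=O\big(\operatorname{length}b_k+\operatorname{length}\bar u(c_k)\big)\longrightarrow0 .$$
So $\bar u$ is constant, a contradiction. The gradient bound follows. It implies bounds on $\dot\gamma$ and on the higher derivatives of $u$.

*Diameter bound.* Choose $\delta>0$ so that the $\delta$-balls about the points of $G$ are disjoint, and likewise for $G'$. This is possible by periodicity.

There is $\hbar>0$ with the following property. If the datum is stationary on $[j-1,j+2]$ and the energy there is less than $\hbar$, then $\gamma([j,j+1])$ lies in the $\delta$-ball about a generator for that datum. Indeed, small energy and the second derivative bound make $|du|$ small. Then $u(s,0)$ is close to $L_r$, and so $\gamma(s)$ is close to a generator, by compactness of $T$ and of $\overline{P\setminus P_\infty}$.

The hypothesis holds for all but at most $3\mathcal E_0/\hbar+O(1)$ integers $j$. Along a run of consecutive integers for which it holds, $\gamma$ stays in one ball. On each remaining interval, $\gamma$ travels a bounded distance. $\square$

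Consequently, solutions of bounded weight whose path $\gamma$ meets a given compact subset of $P$ form a space that is compact up to the usual breaking. Only finitely many of them are rigid. For stationary data, rigidity is understood modulo translation.

Count rigid solutions with coefficient $q^{w(\gamma)}$, with $\gamma(-\infty)$ as input and $\gamma(+\infty)$ as output. This defines matrices
$$d,\quad d',\quad \Phi,\quad \Psi,\quad H,\quad H'$$
over $\Lambda$. The ends of the one-dimensional moduli spaces, for fixed endpoints and weight, give the usual identities: $d$ and $d'$ are differentials, $\Phi$ and $\Psi$ are chain maps, and $H,H'$ are homotopies from their compositions to the identities.

### 5.3. The symbols

Let $\hat d$ be the differential of $\hat C=CF(T,L;R)$, defined using $J$. It is strictly triangular when $S$ is ordered by action. We may therefore choose lifts of the points of $S$ successively, multiplying by large powers of $z$, so that $\hat d$ has entries in $\mathbb F[z]$. After multiplying all of them by a further power of $z$, the lifts lie in $P_\infty$.

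With these lifts, $G$ and $G'$ are index sets as in §4.2. Each consists of the points $z^jx$, for $x\in S$ and $j\ge0$, and finitely many others.

**Lemma 5.2.** *The six matrices are asymptotically Toeplitz. Their symbols are the corresponding Floer operators for $(T,L_r)$ with coefficients in $R$.*

*Proof.* A solution with $\gamma\subset P_\infty$ is the same as a solution with boundary on $T$, together with a boundary lift contained in $P_\infty$. Its weight is zero. Every solution for $T$ has a lift in the interior of $P_\infty$, so the problems for $T$ are regular. By exactness they have finitely many rigid solutions.

The difference from the Toeplitz matrix has two sources. The first consists of lifts of rigid solutions for $T$ that start at some $z^jx$ with $j\ge0$ and leave $P_\infty$. There are finitely many of these.

The second consists of rigid solutions of (6) whose path meets $\overline{P\setminus P_\infty}$ or one of the finitely many extra generators. By (7) and Lemma 5.1, only finitely many of these have weight below any given bound. So the difference is null. $\square$

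For every $t\ge0$, the map $\phi^{-t}$ takes strips for $(T,L,J)$ to strips for $(T,\phi^{-t}L,\phi^{-t}_*J)$, without changing their boundary paths on $T$. The Floer complexes of all these triples are thus identified with $\hat C$. In particular, $d'$ also has symbol $\hat d$.

**Lemma 5.3.** *The symbol $\hat\Phi$ is chain homotopic to the identity of $\hat C$.*

*Proof.* Let $\mathcal R$ be the ring of homotopy classes of $R$-linear chain endomorphisms of $\hat C$. It is a finitely generated $R$-module.

Continuation along the Liouville isotopy from $L$ to $\phi^{-t}L$, followed by the identification above, defines a unit $\Theta_t\in\mathcal R$. We have $[\hat\Phi]=\Theta_a$. Pushing continuation data forward by the Liouville flow preserves solutions and their boundary paths on $T$. Since continuation maps compose up to homotopy,
$$\Theta_{t+t'}=\Theta_{t'}\Theta_t .$$
Thus $\Theta_a$ is the $N$-th power of a unit for every $N\ge1$.

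For each nonzero ideal $I\subset R$, the ring $\mathcal R/I\mathcal R$ is finite. Taking $N$ to be the order of its unit group shows that $\Theta_a-1\in I\mathcal R$. By the structure theorem for modules over the principal ideal domain $R$, we have $\bigcap_{I\ne0}I\mathcal R=0$. Hence $\Theta_a=1$. $\square$

### 5.4. Proof of Theorem 2.3

By (S3), the map $(u,\gamma)\mapsto(\phi^{-a}\circ u,\ z\circ\gamma)$ is a bijection from the solutions counted by $d$ to those counted by $d'$. It divides weights by $\mu$, because
$$z^*i_1^*\lambda=i_0^*(\phi^{-a})^*\lambda=\mu^{-1}i_0^*\lambda .$$
Also, $z$ maps $G_{m-1}$ bijectively onto $G'_m$. Hence $d'_m=\sigma(d_{m-1})$, which is assumption 1 of Proposition 4.1.

Lemmas 5.2 and 5.3 give assumptions 2 and 3. Therefore $\hat C\otimes_R\mathbb K$ is acyclic. This proves Theorem 2.3, and with it Theorem C. $\square$

## 6. Contractible examples

**Proof of Theorem A.** The manifold $M$ is connected with nonempty boundary, so $M$ and $W$ have handle decompositions with indices at most $2$. Choose a Legendrian knot in $\partial W$ isotopic to a meridian of the figure-eight knot in $M\times\{\epsilon\}$. Attach a Weinstein 2-handle along it [We], and call the resulting Liouville domain $V_2$.

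A meridian normally generates $\pi_1(M)$, so $V_2$ is simply connected. It also generates $H_1(M)=\mathbb Z$, and $H_2(M)=0$. Hence $V_2$ is contractible.

Given $V_n$, form $V_n\times D^*S^1$. For $p\in\partial V_n$, the product of $p$ with the zero section is an isotropic circle in the boundary. Its conformal symplectic normal bundle is trivial. Attach a Weinstein 2-handle along it to obtain $V_{n+1}$. This domain is contractible and has a handle decomposition with indices at most $n+1$.

For $n\ge3$, the dual handles of $V_n$ have index at least $3$, so $\pi_1(\partial V_n)=\pi_1(V_n)=1$. By the h-cobordism theorem, $V_n$ is diffeomorphic to the ball.

Enlarge each domain slightly in its completion before taking the next product. Then $V_n$ contains $W\times D^*\mathbb T^{n-2}$ for a small disc bundle. In particular it contains the exact Lagrangian torus $T\times\mathbb T^{n-2}$.

Finally, $H^1(V_n;\mathbb R)=0$, so every symplectic embedding of $V_n$ into a Weinstein manifold is exact. Theorem C excludes such embeddings in dimension $2n$. $\square$

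**Proof of Corollary B.** Given a Liouville domain $Y^{2n}$ with $n\ge3$, join it to $V_n$ by a Weinstein 1-handle. Since $V_n$ is a ball, the inclusion $Y\subset Y\natural V_n$ is isotopic through embeddings to a diffeomorphism. Pull the Liouville form back by this diffeomorphism. The isotopy gives the homotopy of nondegenerate 2-forms, and the new domain contains $V_n$. $\square$

## 7. Bi-contact plugs

We recall the terminology of [Ho]. A *bi-contact plug* is a compact oriented 3-manifold with transverse negative and positive contact structures $\xi_\pm$, whose intersection is directed by a vector field $X$ transverse to the boundary. It is *repelling* if $X$ points outward.

On the maximal invariant set, the linearized flow on $TM/\langle X\rangle$ has a dominated splitting ([Mi]; see [Ho, §2.1]). The plug is *partially hyperbolic* if the dominating line is uniformly expanded.

For a cooriented repelling partially hyperbolic plug, [Ho, §7] produces a Liouville domain
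$$\big([-1,1]\times M,\ (1-s)\alpha_-+(1+s)\alpha_+\big),\qquad \ker\alpha_\pm=\xi_\pm, \tag{8}$$
whose Liouville field is $A\partial_s+BX$ with $B>0$.

**Proof of Theorem D.** Choose a function $\chi_1$ supported in $(-v_0,v_0)$ with $\chi_1'(0)\ne0$. For small $\delta>0$, put
$$\alpha'=\alpha+\delta\,d(\chi_1(v)),\qquad \lambda'=\alpha'+s\beta .$$
The Liouville field $Z'$ still points outward along every face, and $\lambda'$ is Liouville homotopic to $\lambda$.

*The plug.* The form $\alpha'\wedge\beta$ vanishes nowhere. Where $\chi_1'\ne0$, its contraction with $\partial_\theta$ is $-\delta\chi_1'\beta\ne0$. Elsewhere $c\ne0$, and it equals $c\,dy\wedge\beta\ne0$.

The forms $\alpha_\pm=\frac12(\alpha'\pm\epsilon\beta)$ are, up to a factor $2$, the restrictions of $\lambda'$ to two oppositely oriented convex faces. So they are contact forms of opposite signs, with transverse kernels. Orient $M$ so that $\alpha_+$ is positive. After rescaling $s$, the form $\lambda'$ has the shape (8).

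We have $\lambda'(Z')=0$ and $\beta(Z')=d\lambda'(\partial_s,Z')=-\lambda'(\partial_s)=0$. Thus the $M$-component of $Z'$ lies in $\xi_-\cap\xi_+$. It never vanishes, since otherwise $\lambda'$ would be a multiple of $\beta$ at some point. Hence $Z'=A\partial_s+BX$ with $B>0$, where $X$ directs $\xi_-\cap\xi_+$ and points outward along $\partial M$. We have obtained a repelling bi-contact plug.

*Partial hyperbolicity.* Let $p$ lie in the maximal invariant set of $X$. The sets of $s$ for which the forward $Z'$-trajectory of $(p,s)$ exits through the top face, or through the bottom face, are disjoint, open and nonempty. So some trajectory over $p$ never exits.

Its projection is the $X$-orbit of $p$, with uniformly comparable time parameter. The form $\lambda'$ is nowhere zero, annihilates $X$ and $\partial_s$, and is multiplied by $e^t$ under pullback by the Liouville flow. Therefore the norm of the linearized flow on $TM/\langle X\rangle$ grows exponentially, uniformly in $p$. By domination, this norm is comparable to the norm on the dominating line. So the plug is partially hyperbolic.

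*Independence of the defining forms.* Let $\lambda''$ be any Liouville form (8) for this plug, with $B>0$. The direction of $X$ determines the sign of $\alpha_-\wedge\alpha_+$. So, with the coorientation of $\xi_+$ fixed, the defining forms of $\lambda''$ are positive multiples of those of $\lambda'$.

After a fibrewise reparametrization of $s$, we have $\lambda''=e^{\varphi}\lambda'$ for a function $\varphi$. Its Liouville field is $Z'/(1+d\varphi(Z'))$, so $1+d\varphi(Z')>0$. Then $1+t\,d\varphi(Z')>0$ for $0\le t\le1$, and $e^{t\varphi}\lambda'$ is a Liouville homotopy.

The domain of the plug is therefore Liouville homotopic to $W$. By Theorem C, it is not Liouville homotopic to a Weinstein domain. $\square$
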